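\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{cite}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\pH}{\partial_{\mathrm{hor}}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Failure of $C^{1,1}$ regularity for complex Hessian equations]{\textbf{Failure of $C^{1,1}$ regularity for degenerate complex Monge-Amp\`ere and $k$-Hessian equations under the sharp conditions}}
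\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Solutions of the degenerate complex $k$-Hessian equation on a compact K\"ahler manifold have bounded Laplacian if $f^{1/(k-1)}\in C^{1,1}$, or if $k\geq5$ and $f^{3/(2k-2)}\in C^{2,1}$.
For the Christoffel-Minkowski equation each condition gives full $C^{1,1}$ regularity, and the first also does for the real Monge-Amp\`ere equation.
We prove that in the complex case neither condition does.
On every compact K\"ahler manifold of dimension $n$, and for every $2\leq k\leq n$, we construct $f\geq0$ such that $f^{j/(2k-2)}\in C^{j}$ for all $j\geq1$ and the solution is not $C^{1,1}$.
The same happens for the Dirichlet problem in the ball with zero boundary values, so the complex analogue of the Guan-Trudinger-Wang theorem is false.
\end{abstract}

\maketitle

\section{Introduction}

By Yau's theorem \cite{Yau1978}, the complex Monge-Amp\`ere equation with a smooth positive right-hand side has a smooth solution.
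If the right-hand side may vanish, the most one can expect is $C^{1,1}$ regularity, and a basic problem is to decide which conditions on the data guarantee it.

Let $(M,\omega)$ be a compact connected K\"ahler manifold of complex dimension $n$, let $2\leq k\leq n$, and write $dd^{c}=\sqrt{-1}\partial\bar{\partial}$.
The complex $k$-Hessian equation is
\begin{equation}\label{eq:main}
\binom{n}{k}(\omega+dd^{c}u)^{k}\wedge\omega^{n-k}=f\omega^{n},
\end{equation}
where $f\geq0$ satisfies
\begin{equation}\label{eq:comp}
\int_{M}f\omega^{n}=\binom{n}{k}\int_{M}\omega^{n}.
\end{equation}
The case $k=n$ is the complex Monge-Amp\`ere equation.
In terms of the eigenvalues $\lambda$ of $\omega+dd^{c}u$ with respect to $\omega$, equation \eqref{eq:main} reads $\sigma_{k}(\lambda)=f$, where $\sigma_{k}$ is the $k$-th elementary symmetric function.
A smooth function $u$ is \emph{$k$-admissible} if $\lambda$ lies in the cone
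\[
\Gamma_{k}:=\{\lambda\in\mathbb{R}^{n}:\ \sigma_{1}(\lambda)>0,\dots,\sigma_{k}(\lambda)>0\}.
\]
For a uniform limit of $k$-admissible functions, the left side of \eqref{eq:main} is the weak limit of the corresponding measures \cite{Blocki2005,Lu2013}.
A bounded weak solution is unique up to a constant \cite{DinewLu2015}.

Two conditions on $f$ mark the threshold for second-order estimates:
\begin{equation}\label{eq:sharp}
f^{\frac{1}{k-1}}\in C^{1,1}\qquad\text{and}\qquad f^{\frac{3}{2k-2}}\in C^{2,1}.
\end{equation}
For real equations they are known to give $C^{1,1}$ solutions in several settings.
Under the first condition, this was proved by Guan \cite{Guan1997} and Guan-Trudinger-Wang \cite{GTW1999} for the Monge-Amp\`ere equation, by Guan-Zhang \cite{GuanZhang2021} for the Christoffel-Minkowski equation, and recently by Lyu \cite{Lyu2026b} for the $2$-Hessian equation.
Lyu \cite{Lyu2026} treated the Christoffel-Minkowski equation under the second condition.

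For \eqref{eq:main} the known conclusion is that $u$ is \emph{almost} $C^{1,1}$, meaning that $\Delta u$ is bounded.
Under the first condition this is due to B{\l}ocki \cite{Blocki2003} for $k=n$ and to Dinew-Pli\'s-Zhang \cite{DPZ2019} for all $k$.
Under the second it is due to Lyu \cite{Lyu2026}, for $k\geq5$.
The last two works build on Hou-Ma-Wu \cite{HMW2010} and Dinew-Ko{\l}odziej \cite{DK2017}.
Following Chu-Tosatti-Weinkove \cite{CTW2017}, bounds for the full real Hessian were obtained by Chu \cite{Chu2021} and Chu-McCleerey \cite{ChuMcCleerey2021}, but these depend on second derivatives of $f^{1/k}$.
In the other direction, Pli\'s \cite{Plis2005} and Dinew-Pli\'s-Zhang \cite{DPZ2019} adapted an example of Wang \cite{Wang1995} to show that the exponent $1/(k-1)$ cannot be increased.

These results leave open whether \eqref{eq:sharp} implies $u\in C^{1,1}$, as in the real case; the question of the optimal condition for $C^{1,1}$ regularity is raised in \cite{DPZ2019}.
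We show that it does not, for any $k$ and on any manifold.

\begin{theorem}\label{thm:main}
Let $(M,\omega)$ be a compact connected K\"ahler manifold of dimension $n$, let $2\leq k\leq n$, and let $x_{*}\in M$.
There is a function $f\geq0$, smooth and positive on $M\setminus\{x_{*}\}$ and satisfying \eqref{eq:comp}, such that
\begin{equation}\label{eq:all}
f^{\frac{j}{2k-2}}\in C^{j}\quad\text{for every integer}\ j\geq1,
\end{equation}
and the solution $u$ of \eqref{eq:main} is not $C^{1,1}$ in any neighborhood of $x_{*}$.

Moreover, there are smooth $k$-admissible solutions $u_{i}$ of \eqref{eq:main}, with right-hand sides $f_{i}>0$, such that $f_{i}^{j/(2k-2)}\to f^{j/(2k-2)}$ in $C^{j}(M)$ for every $j\geq1$, while $\|u_{i}\|_{C^{2}(M)}\to\infty$ and $u_i\to u$ uniformly.
\end{theorem}

The cases $j=2$ and $j=3$ of \eqref{eq:all} imply the two conditions \eqref{eq:sharp}.
Thus $u$ has bounded Laplacian by \cite{DPZ2019}, and the word ``almost'' cannot be removed from the theorems of \cite{Blocki2003,DPZ2019,Lyu2026}.
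For instance, every compact K\"ahler surface carries a nonnegative $C^{2}$ volume form whose Monge-Amp\`ere potential is not $C^{1,1}$.

The construction is local, so it also applies to the Dirichlet problem.

\begin{theorem}\label{thm:dir}
Let $D\subset\CC^{n}$ be a smooth bounded strictly pseudoconvex domain, let $\omega$ be the Euclidean K\"ahler form, let $2\leq k\leq n$, and let $x_{*}\in D$.
There is a function $f\geq0$, smooth and positive on $\overline{D}\setminus\{x_{*}\}$ and satisfying \eqref{eq:all}, such that the solution of \eqref{eq:main} in $D$ with $u=0$ on $\partial D$ is not $C^{1,1}$ in any neighborhood of $x_{*}$.
\end{theorem}

\begin{remark}
Under the first condition in \eqref{eq:sharp}, differentiating $\log\sigma_{k}=\log f$ twice gives a term bounded below by $-Cf^{-1/(k-1)}$.
The trace of the linearized operator is at least $c(\sigma_{1}/f)^{1/(k-1)}$, and so it absorbs this term when $\sigma_{1}$ is bounded below.
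This is automatic at a maximum of the Laplacian, but not at a maximum of the real Hessian.
Theorem \ref{thm:main} includes flat tori.
Hence the real Hessian estimate of \cite{Blocki2012} for nonnegative bisectional curvature cannot hold with a constant that depends on $f$ only through $\|f^{1/(n-1)}\|_{C^{1,1}}$ and $\|f^{1/n}\|_{C^{0,1}}$.
The case $f^{1/n}\in C^{1,1}$, and with it the application to geodesics, is not affected.
\end{remark}

We describe the idea of the proof.
Suppose that the complex Hessian of a potential has rank one, with a small eigenvalue $\mu$.
Its kernel is tangent to a foliation by complex hypersurfaces.
We perturb the equation in a very thin tube around one leaf, where only derivatives in the transverse variable $y$ matter for \eqref{eq:all}.
Moving along the leaf, we switch on the classical function $\mu\re(y^{2})\log|y|$ one scale after another.
After $N$ scales the real Hessian has size $\mu N$.
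If the switching is governed by a function $\tau$ on the leaf with $dd^{c}\tau$ Euclidean and $d\tau=0$, then the $C^{2}$ norm of $f^{1/(k-1)}$ is only $\mu^{k/(k-1)}N$, up to logarithms.

No such $\tau$ exists.
However, it exists in an averaged sense on suitable many-sheeted domains over the ball, where $\tau$ plays the role of the time elapsed along a Brownian path.
We show that these domains occur as leaves for arbitrarily small smooth perturbations of a fixed potential.
A barrier argument then shows that the true solution follows the model.

Three classical ideas enter the construction of the domains: the analogy between lacunary series and martingales, the representation of holomorphic martingales by analytic discs (compare Bu-Schachermayer \cite{BS1992}), and Koebe's method of unwinding a covering by successive elementary maps.
The statements of this kind that we need are proved below.

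\par\vspace{2mm}
\textbf{Notation.}
We put $m:=n-1$, $p_{j}:=j/(2k-2)$ and $\theta:=1/(2k)$.
Points of $\CC^{n}$ are written $x=(x_{0},x')\in\CC\times\CC^{m}$, and $\BB_{R}:=\{|x|<R\}$.
We work with a smooth Hermitian metric $g$ on $\overline{\BB}_{4}$.
The positive constants $c,C,N_{0}$ depend only on $n$, $k$ and bounds for $g$, $g^{-1}$ and the derivatives of $g$; a constant $C_{j}$ may also depend on $j$.
\par\vspace{2mm}

Section 2 contains preliminary facts.
The model function is built in Section 3 and the leaves in Section 4.
Section 5 combines them and proves Theorems \ref{thm:main} and \ref{thm:dir}.
Two auxiliary lemmas are proved in the Appendix (Section 6).

\section{Preliminaries}

Hermitian forms are regarded as real quadratic functions of a $(1,0)$ vector.
Thus $|\vartheta|^{2}$ is the rank one form defined by a covector $\vartheta$, and $\cL w:=\sum w_{a\bar{b}}\,dx_{a}d\bar{x}_{b}$ is the Levi form of $w$.
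We write $\sigma_{k}(A;g)$, or just $\sigma_{k}(A)$, for $\sigma_{k}$ of the eigenvalues of $A$ with respect to $g$.
We set $\sigma_{k}[w]:=\sigma_{k}(\cL w)$, and call $w$ \emph{admissible} if the eigenvalues of $\cL w$ lie in $\Gamma_{k}$.
If the eigenvalues of $A$ lie in $\Gamma_{k}$ and $A\leq A'$, then $\sigma_{k}(A)\leq\sigma_{k}(A')$.

Expansion in principal minors gives, for $\vartheta\neq0$,
\begin{equation}\label{eq:rank}
\sigma_{k}\big(A+|\vartheta|^{2};g\big)=\sigma_{k}(A;g)+\|\vartheta\|_{g}^{2}\,\sigma_{k-1}\big(A|_{\ker\vartheta};g|_{\ker\vartheta}\big).
\end{equation}
Since $k\geq2$, expansion in powers of $t$ gives
\begin{equation}\label{eq:shift}
\sigma_{k}(A+tg)\geq\sigma_{k}(A)+t^{k-1}\sigma_{1}(A)\quad\text{for}\ A\geq0,\ t\geq0.
\end{equation}

Fix a smooth convex function $\gamma$ on $\mathbb{R}$ such that $\gamma(t)=0$ for $t\leq0$, $\gamma'(t)=e^{-1/t}$ for small $t>0$, and $\gamma(t)=t-1$ for $t\geq2$.
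Then
\begin{equation}\label{eq:gamma}
0\leq\gamma'\leq1\quad\text{and}\quad|\gamma^{(l)}|\leq C_{l}(\gamma')^{1-\theta}\quad\text{for}\ l\geq1.
\end{equation}
All cutoff functions take values in $[0,1]$.
Replacing $\chi$ by $\gamma'(2\chi)$, we may and do assume that each derivative of a cutoff function $\chi$ is bounded by a multiple of $\chi^{1-\theta}$.
The next lemma is proved in the Appendix.

\begin{lemma}\label{lem:root}
Let $f\geq0$ be smooth on a closed ball, and suppose that $|D^{l}f|\leq\Lambda f^{1-\theta}$ for $0\leq l\leq j$, where $j\geq1$.
Then $f^{p_{j}}\in C^{j}$, with norm bounded in terms of $\Lambda$ and $j$.
Moreover, $(f+\epsilon)^{p_{j}}\to f^{p_{j}}$ in $C^{j}$ as $\epsilon\downarrow0$.
\end{lemma}

We use two results from the literature.
The first is a special case of a theorem of Collins-Picard, and the second is Savin's small perturbation theorem.

\begin{lemma}[{\cite[Theorem 1.1]{CP2022}}]\label{lem:CP}
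Let $R\leq4$ and let $f>0$ be smooth on $\overline{\BB}_{R}$.
If $\underline{u}\in C^{\infty}(\overline{\BB}_{R})$ is admissible and $\sigma_{k}[\underline{u}]\geq f$, then there is an admissible $u\in C^{\infty}(\overline{\BB}_{R})$ with $\sigma_{k}[u]=f$ in $\BB_{R}$ and $u=\underline{u}$ on $\partial\BB_{R}$.
\end{lemma}

\begin{lemma}[{\cite[Theorem 1.1]{Savin2007}}]\label{lem:Savin}
Let $F(Q,x)$ be a smooth function of a real symmetric matrix $Q$ and a point $x$ of a closed ball.
Assume that $F$ is nondecreasing in $Q$, uniformly elliptic for $Q$ near $0$, and that $F(0,x)=0$.
If solutions $v_{i}$ of $F(D^{2}v_{i},x)=0$ tend to $0$ uniformly, then they tend to $0$ in $C^{2,\alpha}$ on the concentric ball of half the radius, for some $\alpha>0$.
\end{lemma}

By the Schauder estimates, the convergence in Lemma \ref{lem:Savin} then holds in $C^{\infty}$ on smaller balls.

An \emph{elementary exponential} is a map $\CC^{m}\to\CC^{m}$ that replaces one coordinate $\xi_{i}$ by $a+e^{\xi_{i}}$, for some $a\in\CC$, and keeps the others.
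An \emph{exponential tower} is a finite composition of such maps.
It is a local biholomorphism.
The following one-variable lemma is also proved in the Appendix.

\begin{lemma}\label{lem:Koebe}
Let $A\subset\CC$ be finite, let $p:\Sigma\to\CC\setminus A$ be the universal covering, and let $U\Subset\Sigma$ be open and connected.
Then $p=\Pi\circ\xi$, where $\Pi:\CC\to\CC$ is an exponential tower and $\xi:\Sigma\to\CC$ is holomorphic and injective on $U$.
\end{lemma}

\section{The model function}

Let $N\geq N_{0}$ and $K:=(\log N)^{2}$.
For $(y,z,h)\in\CC\times\CC^{m}\times\CC$, set
\[
\tau:=|z|^{2}-\re h,\qquad\alpha:=\sum_{i=1}^{m}\bar{z}_{i}\,dz_{i},\qquad X:=\big\{|z|<2,\ \tau>-K^{-2}\big\}.
\]
For a function $\varphi$ on $X$, let $\pH\varphi$ and $\cH\varphi$ be the forms in $(dy,dz)$ obtained from $\partial\varphi$ and $\cL\varphi$ by substituting $dh=2\alpha$.
They obey the same product and chain rules as $\partial$ and $\cL$.
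The purpose of this substitution is that
\begin{equation}\label{eq:clock}
\pH\tau=0\quad\text{and}\quad\cH\tau=|dz|^{2}.
\end{equation}

A positive Hermitian form $H$ in $(dy,dz)$ can be written uniquely as
\begin{equation}\label{eq:schur}
H=H_{y\bar{y}}|dy+\varpi|^{2}+H^{\flat},
\end{equation}
where the covector $\varpi$ and the form $H^{\flat}$ involve only $dz$.
The form $H^{\flat}$ is the Schur complement; it is the minimum of $H$ over $dy$.
Define
\begin{equation}\label{eq:S}
\cS_{z}(H):=H_{y\bar{y}}\,\|dx_{0}\|_{g}^{2}\,\sigma_{k-1}\big(H^{\flat};g|_{\ker dx_{0}}\big),
\end{equation}
with $g$ evaluated at $(0,z)$ and $\ker dx_{0}$ identified with $\CC^{m}$.
In Section 5 this operator will arise as the limit of $\sigma_{k}$ in thin tubes.

\begin{lemma}\label{lem:model}
There is a smooth real function $\Psi$ on $X$, bounded together with each of its derivatives, such that $W:=|y|^{2}+\Psi$ and $H:=\cH W$ have the following properties.

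$(\mathrm{i})$ $H$ is positive definite, uniformly on $X\cap\{\tau\leq T\}$ for each $T$.

$(\mathrm{ii})$ $\Psi=0$ where $|z|=1$.

$(\mathrm{iii})$ With $r_{0}:=e^{-N/4}$ and $y_{0}:=\sqrt{-1}\,r_{0}$,
\[
\Psi(y_{0},0,0)+\Psi(-y_{0},0,0)-2\Psi(0,0,0)\geq cNr_{0}^{2}.
\]

$(\mathrm{iv})$ The function $\cF:=\cS_{z}(H)$ is bounded, is independent of $y$ for $|y|\geq1$, and satisfies
\begin{equation}\label{eq:Fbound}
\big|D_{y}^{j}\cF^{p_{j}}\big|\leq C_{j}(\log N)^{C_{j}}N^{j/2}\quad\text{on}\ X,\ \text{for every}\ j\geq1.
\end{equation}
Here $D_{y}$ denotes real derivatives in $y$.
\end{lemma}

\begin{proof}
Put
\[
t:=\tanh(K^{2}\tau)\quad\text{and}\quad s:=t+\gamma\big(8|z|^{2}-3-t\big).
\]
Then $s\geq t>-\tanh1$.
We have $s=t$ for $|z|\leq1/2$, and $s=4$ for $|z|=1$.
By \eqref{eq:clock},
\begin{equation}\label{eq:s}
\pH s=8\gamma'\alpha,\qquad\cH s=\big[(1-\gamma')K^{2}(1-t^{2})+8\gamma'\big]|dz|^{2}+64\gamma''|\alpha|^{2}.
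\end{equation}
In particular, $\pH s=0$ for $|z|\leq1/2$, and $\cH s$ is uniformly positive in $dz$ on $\{\tau\leq T\}$.
Next put
\[
r^{2}:=e^{N(s-1/2)},\qquad P:=|y|^{2}+r^{2},\qquad E:=e^{-Kh},\qquad a:=|E|e^{s}.
\]
On $\{s\leq3/4\}$ we have $|t|<\tanh1$, that is, $|\tau|<K^{-2}$.
Since $|E|=e^{K(\tau-|z|^{2})}$, on this set
\begin{equation}\label{eq:a}
|dz|^{2}\leq\cH s\leq CK^{2}|dz|^{2}\quad\text{and}\quad c|E|\leq a\leq Ce^{-K|z|^{2}}.
\end{equation}

Fix smooth functions $\kappa$ on $\mathbb{R}$ and $b,\ell$ on $(0,\infty)$ as follows.
The cutoff $\kappa$ equals $1$ on $(-\infty,1/2]$ and $0$ on $[3/4,\infty)$.
For $P\leq1/4$ we have $b(P)=P$ and $\ell(P)=\log P$.
For $P\geq1$, $b$ is constant and $\ell=0$.
The function $b$ is nondecreasing.
Define
\[
W:=P-e^{7N/2}+\epsilon_{0}V,\qquad V:=\kappa(s)\,a\,b(P)+\re(Ey^{2})\,\ell(P),
\]
where $\epsilon_{0}\in(0,1)$ will be chosen independently of $N$.

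The function $V$ vanishes for $s\geq3/4$, which gives $(\mathrm{ii})$.
For fixed $N$, the function $s$ has bounded derivatives, $P\geq e^{-2N}$, $E$ is bounded on $\{s\leq3/4\}$, and $\Psi=W-|y|^{2}$ is independent of $y$ for $|y|\geq1$.
Hence $\Psi$ and each of its derivatives are bounded.
At $(z,h)=(0,0)$ we have $s=0$, $E=a=1$ and $r=r_{0}$, so
\[
\Psi(\pm y_{0},0,0)-\Psi(0,0,0)=\epsilon_{0}r_{0}^{2}\big(1-\log(2r_{0}^{2})\big)\geq\tfrac{1}{2}\epsilon_{0}Nr_{0}^{2}.
\]
This is $(\mathrm{iii})$.
For $(\mathrm{i})$ and $(\mathrm{iv})$, we note that
\[
\pH P=\bar{y}\,dy+Nr^{2}\pH s,\qquad\cH P=|dy|^{2}+r^{2}Z,
\]
where $Z:=N\cH s+N^{2}|\pH s|^{2}$.
By the Cauchy-Schwarz inequality,
\begin{equation}\label{eq:CS}
|\pH P|^{2}\leq P\,\cH P.
\end{equation}
We will prove \eqref{eq:Fbound} and the inequality $H\geq\frac{1}{2}\cH P$, which implies $(\mathrm{i})$.
By continuity, it is enough to treat the following two cases.

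\par\vspace{2mm}
\textbf{Case 1:} $P>1$.
Here $V=b(1)\kappa(s)a$, so $H$ is locally independent of $y$ and \eqref{eq:Fbound} is trivial.
Since $\log|E|$ is pluriharmonic,
\begin{equation}\label{eq:Ha}
\pH a=a(\pH s-K\alpha),\qquad\cH a=a\big(\cH s+|\pH s-K\alpha|^{2}\big).
\end{equation}
Thus $\cH V\geq0$ unless $1/2\leq s\leq3/4$.
In that range, \eqref{eq:a} gives $\cH V\geq-CK^{2}|dz|^{2}$ and $r^{2}Z\geq N|dz|^{2}$.
Hence $H\geq\frac{1}{2}\cH P$ for $N\geq N_{0}$.

\par\vspace{2mm}
\textbf{Case 2:} $P<1$.
Here $s<1/2$, so $\kappa(s)=1$ and \eqref{eq:a} applies.
Since $\re(Ey^{2})$ is pluriharmonic,
\begin{align}\label{eq:HV}
\cH V&=b\,\cH a+\re\Big[\big(2b'\pH a+\ell'\pH(Ey^{2})\big)\overline{\pH P}\Big]\\
&\quad+\big(ab'+\re(Ey^{2})\ell'\big)\cH P+\big(ab''+\re(Ey^{2})\ell''\big)|\pH P|^{2},\nonumber
\end{align}
where $\pH(Ey^{2})=2E(y\,dy-Ky^{2}\alpha)$.
Only derivatives of $\ell$ occur in \eqref{eq:HV}, and
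\begin{equation}\label{eq:symbol}
b\geq cP,\qquad|b^{(i)}|\leq C_{i}P^{1-i}\ \ (i\geq0),\qquad|\ell^{(i)}|\leq C_{i}P^{-i}\ \ (i\geq1).
\end{equation}
Set $\mathcal{B}:=aP(\cH s+K^{2}|\alpha|^{2})$.
As $|\pH s|^{2}\leq C\cH s$, formula \eqref{eq:Ha} gives $b\,\cH a\geq c\mathcal{B}$.
Using \eqref{eq:CS}, \eqref{eq:symbol} and $a\leq C$ in the remaining terms of \eqref{eq:HV}, we find
\[
\cH V\geq c\mathcal{B}-C\cH P-C\sqrt{\mathcal{B}\,\cH P}\geq\tfrac{c}{2}\mathcal{B}-C\cH P.
\]
We now fix $\epsilon_{0}$ so small that $H\geq\frac{1}{2}\cH P+c\mathcal{B}$, with a new constant $c$.
This proves $(\mathrm{i})$, and it also gives
\begin{equation}\label{eq:lower}
H_{y\bar{y}}\geq\tfrac{1}{2},\qquad H^{\flat}\geq c\lambda|dz|^{2},\qquad\text{where}\ \lambda:=Nr^{2}+aP.
\end{equation}

It remains to estimate the derivatives in $y$.
Put $\Lambda:=K^{2}$ if $|z|\leq1/2$, and $\Lambda:=N$ otherwise.
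By \eqref{eq:s} and \eqref{eq:a}, the coefficients of $N\pH s$, $K\alpha$ and $\cH s$ are bounded by $C\Lambda$, and those of $Z$ by $CN\Lambda$.
In \eqref{eq:HV}, the variable $y$ enters only through monomials in $y,\bar{y}$ and through the functions in \eqref{eq:symbol}.
Since $|y|,r\leq\sqrt{P}$, each derivative in $y$ costs a factor $P^{-1/2}$.
The three blocks of $\cH V$ therefore satisfy, for $i\geq0$,
\begin{gather*}
\big|D_{y}^{i}(\cH V)_{y\bar{y}}\big|\leq C_{i}aP^{-i/2},\qquad\big|D_{y}^{i}(\cH V)_{y\bar{z}}\big|\leq C_{i}\Lambda aP^{(1-i)/2},\\
\big|D_{y}^{i}(\cH V)_{z\bar{z}}\big|\leq C_{i}\Lambda^{2}a(P+Nr^{2})P^{-i/2}.
\end{gather*}
Let $\vartheta:=a(P+Nr^{2})/\lambda$, so that $ca\leq\vartheta\leq C$.
The form $\cH P$ is independent of $y$ and has no mixed block.
Together with $H_{y\bar{y}}\geq1/2$, this gives
\[
\big|D_{y}^{i}(H_{y\bar{y}}-1)\big|\leq C_{i}\vartheta P^{-i/2},\qquad\big|D_{y}^{i}(H^{\flat}-r^{2}Z)\big|\leq C_{i}\Lambda^{2}\vartheta\lambda P^{-i/2}.
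\]
In particular, $H^{\flat}\leq C\Lambda^{2}\lambda|dz|^{2}$.
From \eqref{eq:S} and \eqref{eq:lower} we obtain
\[
c\lambda^{k-1}\leq\cF\leq C(\Lambda^{2}\lambda)^{k-1},\qquad|D_{y}^{i}\cF|\leq C_{i}\Lambda^{2k}\vartheta\cF P^{-i/2}\quad(i\geq1).
\]
By the chain rule,
\begin{equation}\label{eq:Fj}
\big|D_{y}^{j}\cF^{p_{j}}\big|\leq C_{j}\Lambda^{(2k+1)j}\,\vartheta\,(\lambda/P)^{j/2}.
\end{equation}
We have $\lambda/P\leq CN$.
If $|z|\leq1/2$, then $\Lambda=(\log N)^{4}$ and \eqref{eq:Fbound} follows.
If $|z|>1/2$, we use $\vartheta\leq C\sqrt{\vartheta}\leq C(aNP/\lambda)^{1/2}$ and $a\leq Ce^{-K/4}$.
The right side of \eqref{eq:Fj} is then at most
\[
C_{j}N^{(2k+2)j}e^{-(\log N)^{2}/8}\leq C_{j}.
\]
This completes the proof of Lemma \ref{lem:model}.
\end{proof}

\section{Many-sheeted leaves}

No holomorphic function $h(z)$ satisfies $dh=2\alpha$.
The next lemma solves this equation on a many-sheeted domain, up to an error that is absorbed by a small plurisubharmonic function.

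\begin{lemma}\label{lem:domain}
Let $T>0$ and $0<\eta<1$.
There are an exponential tower $\Pi:\CC^{m}\to\CC^{m}$, a bounded domain $\Omega\subset\CC^{m}$, a point $o\in\Omega$, a function $h$ holomorphic near $\overline{\Omega}$, and a smooth function $\beta\leq0$ on $\Omega$ with the following properties, where
\[
\tau:=|\Pi|^{2}-\re h\quad\text{and}\quad\cE:=dh-2\sum_{i=1}^{m}\overline{\Pi}_{i}\,d\Pi_{i}.
\]

$(\mathrm{i})$ $\Pi(o)=0$, $h(o)=0$ and $\beta(o)\geq-\eta$.

$(\mathrm{ii})$ $-\eta\leq\tau\leq m(T+1)$ and $\cL\beta\geq|\cE|^{2}$ in $\Omega$.

$(\mathrm{iii})$ At each point of $\partial\Omega$, either $\tau\geq T$ or $\limsup\beta\leq-1$.
\end{lemma}

\begin{proof}
Put $\eta':=\eta/m^{2}$.
We first work on the unit disc.
Let $d$ be a large integer, $n_{j}:=2^{j-1}$ for $1\leq j\leq d$, and $\delta^{2}:=(T+1)/d$.
Consider the polynomials
\[
\phi(\zeta):=\delta\sum_{j=1}^{d}\zeta^{n_{j}},\qquad h_{1}(\zeta):=2\delta^{2}\sum_{1\leq i<j\leq d}\zeta^{n_{j}-n_{i}}.
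\]
The subharmonic function $\tau_{1}:=|\phi|^{2}-\re h_{1}$ is given by
\[
\tau_{1}=\delta^{2}\sum_{j}|\zeta|^{2n_{j}}-2\delta^{2}\sum_{i<j}\big(1-|\zeta|^{2n_{i}}\big)\re\zeta^{n_{j}-n_{i}}.
\]
Thus $\tau_{1}=T+1$ on the unit circle, and $\tau_{1}\leq T+1$ in the disc.
Write $|\zeta|=e^{-t}$ with $t\geq0$.
We have $1-|\zeta|^{2n_{i}}\leq2n_{i}t$, $\sum_{i<j}n_{i}\leq n_{j}$, and $n_{j}-n_{i}\geq n_{j}/2$ for $i<j$.
Hence
\[
\tau_{1}\geq-4\delta^{2}\sum_{j}n_{j}te^{-n_{j}t/2}\geq-C\delta^{2}
\]
and
\[
|\zeta\partial_{\zeta}\tau_{1}|\leq C\delta^{2}\sum_{j}n_{j}(1+n_{j}t)e^{-n_{j}t/2}\leq C\delta^{2}\sum_{j}n_{j}e^{-n_{j}t/4}.
\]
Let $\beta_{0}\leq0$ vanish on the unit circle and solve
\[
\partial_{\zeta}\partial_{\bar{\zeta}}\beta_{0}=4|\partial_{\zeta}\tau_{1}|^{2}=\big|h_{1}'-2\bar{\phi}\phi'\big|^{2}.
\]
Green's formula gives
\[
-\beta_{0}(0)\leq C\delta^{4}\int_{0}^{\infty}t\Big(\sum_{j}n_{j}e^{-n_{j}t/4}\Big)^{2}dt\leq C\delta^{4}\sum_{i,j}\frac{n_{i}n_{j}}{(n_{i}+n_{j})^{2}}\leq C\delta^{4}d.
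\]
Since $\delta^{4}d=(T+1)^{2}/d$, we can fix $d$ so that $\tau_{1}\geq-\eta'$ in the disc and $\beta_{0}(0)\geq-\eta'/2$.

Next we remove the branch points of $\phi$.
Let $A$ be the finite set of its critical values.
The monic integer polynomial $\phi/\delta$ has derivative $1$ modulo $2$, so its discriminant is odd.
Hence its roots are simple, and $0\notin A$.
Let $\zeta:\Sigma\to\CC\setminus\phi^{-1}(A)$ be the universal covering, and choose $o_{1}\in\Sigma$ with $\zeta(o_{1})=0$.
Then $\phi\circ\zeta$ is the universal covering of $\CC\setminus A$.

Exhaust $\Sigma$ by increasing smoothly bounded domains $U_{\nu}\Subset\Sigma$ that contain $o_{1}$.
Let $\Omega_{\nu}$ be the component of $U_{\nu}\cap\{|\zeta|<1\}$ containing $o_{1}$, and let $b_{\nu}$ be the harmonic measure of $\partial\Omega_{\nu}\cap\{|\zeta|<1\}$ in $\Omega_{\nu}$.
This part of the boundary is smooth and relatively open, so $b_{\nu}$ tends to $1$ at each of its points.
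The number $b_{\nu}(o_{1})$ is the probability that the lift of planar Brownian motion started at $0$ leaves $U_{\nu}$ before the motion reaches the unit circle.
Almost surely the motion avoids the finite set $\phi^{-1}(A)$, and then its lift up to that time is a compact path in $\Sigma$.
Hence $b_{\nu}(o_{1})\to0$.

Fix $\nu$ with $b_{\nu}(o_{1})\leq\eta'/2$, and put $\Omega':=\Omega_{\nu}$ and $\beta_{1}:=\beta_{0}\circ\zeta-b_{\nu}$.
By Lemma \ref{lem:Koebe}, a neighborhood of $\overline{\Omega'}$ has a coordinate $\xi$ in which $\phi\circ\zeta$ is an exponential tower $\Pi'$.
We regard $\Omega'$ as a plane domain, and $h_{1},\tau_{1},\beta_{1}$ as functions of $\xi$.
Then $\beta_{1}\leq0$ and $\beta_{1}(o_{1})\geq-\eta'$, and
\[
\cL\beta_{1}=\big|dh_{1}-2\overline{\Pi'}\,d\Pi'\big|^{2}.
\]
At each point of $\partial\Omega'$, either $\tau_{1}=T+1$ or $\limsup\beta_{1}\leq-1$.

Finally, set $\Omega:=(\Omega')^{m}$, $o:=(o_{1},\dots,o_{1})$ and
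\[
\Pi_{i}(\xi):=\Pi'(\xi_{i}),\qquad h(\xi):=\sum_{i=1}^{m}h_{1}(\xi_{i}),\qquad\beta(\xi):=m\sum_{i=1}^{m}\beta_{1}(\xi_{i}).
\]
The inequality $\cL\beta\geq|\cE|^{2}$ follows from the Cauchy-Schwarz inequality.
The other assertions follow from the one-variable ones, since $\tau=\sum_{i}\tau_{1}(\xi_{i})$.
\end{proof}

We now show that every exponential tower is approximated by a leaf of a small plurisubharmonic perturbation of $\re x_{0}$.
The basic example is the helicoid $x_{0}+\epsilon\log(x_{1}-a)=0$, which is a leaf of $\re x_{0}+\epsilon\log|x_{1}-a|$.

\begin{lemma}\label{lem:leaf}
Let $\Pi:\CC^{m}\to\CC^{m}$ be an exponential tower, let $\cK\subset\CC^{m}$ be compact, let $J\geq2$, and let $0<\eta<1$.
There are smooth functions $G$ and $\lambda\geq0$ on $\CC^{n}$, and an injective holomorphic map $\Theta(v,\xi)$ from a neighborhood of $\{0\}\times\cK$ in $\CC\times\CC^{m}$ to $\CC^{n}$, with the following properties.

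$(\mathrm{i})$ On $\overline{\BB}_{4}$ we have $\|G\|_{C^{J+2}}\leq\eta$, $\cL G\geq\lambda|dx|^{2}$, and $|D^{l}\cL G|\leq\lambda^{1-\theta}$ for $0\leq l\leq J$.

$(\mathrm{ii})$ On the image of $\Theta$ we have $\re x_{0}+G=\re v$.

$(\mathrm{iii})$ The map $\Theta(0,\cdot)-(0,\Pi)$ and its differential are bounded by $\eta$ on $\cK$.
\end{lemma}

\begin{proof}
Write $\Pi=E_{1}\circ\cdots\circ E_{d}$, where $E_{\nu}$ replaces the coordinate $\xi_{i}$, $i=i(\nu)$, by $a_{\nu}+e^{\xi_{i}}$.
Let $q_{1},\dots,q_{d}$ be large integers, and put $Q_{\nu}:=q_{1}\cdots q_{\nu}$.
We define maps $\mathsf{S}_{\nu}$ and $\mathsf{T}_{\nu}$ of the variables $(Y,\xi)\in\CC\times\CC^{m}$.
They change only $Y$ and $\xi_{i}$, by the rules
\begin{align*}
\mathsf{S}_{\nu}&:\ (Y,\xi_{i})\mapsto\big(1-\xi_{i}/q_{\nu},\ a_{\nu}+Y(1-\xi_{i}/q_{\nu})^{-q_{\nu}}\big),\\
\mathsf{T}_{\nu}&:\ (Y,\xi_{i})\mapsto\big((\xi_{i}-a_{\nu})Y^{q_{\nu}},\ q_{\nu}(1-Y)\big).
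\end{align*}
Also let $\mathsf{S}_{0}(Y,\xi):=(\log Y,\xi)$ for $|Y-1|<1$, and $\mathsf{T}_{0}(x_{0},x'):=(e^{x_{0}},x')$.
Each $\mathsf{T}_{\nu}$ is entire, and $\mathsf{T}_{\nu}\circ\mathsf{S}_{\nu}$ is the identity.

Write $\mathsf{T}_{\nu}\circ\cdots\circ\mathsf{T}_{0}=(Y_{\nu},\Xi_{\nu})$, and set $F_{\nu}:=(\Xi_{\nu-1})_{i(\nu)}-a_{\nu}$.
The entire function $F_{\nu}$ depends only on $q_{1},\dots,q_{\nu-1}$.
Since $Y_{\nu}=F_{\nu}Y_{\nu-1}^{q_{\nu}}$, we have
\begin{equation}\label{eq:logY}
\frac{1}{Q_{d}}\log|Y_{d}|=\re x_{0}+\sum_{\nu=1}^{d}\frac{1}{Q_{\nu}}\log|F_{\nu}|.
\end{equation}
Define
\[
\Theta(v,\xi):=\mathsf{S}_{0}\circ\mathsf{S}_{1}\circ\cdots\circ\mathsf{S}_{d}\big(e^{Q_{d}v},\xi\big).
\]

As $q_{\nu}\to\infty$, the map $\mathsf{S}_{\nu}$ converges locally uniformly to the map $(Y,\xi_{i})\mapsto(1,a_{\nu}+Ye^{\xi_{i}})$.
Hence, as $\min_{\nu}q_{\nu}\to\infty$,
\[
\mathsf{S}_{\nu}\circ\cdots\circ\mathsf{S}_{d}(1,\xi)\to\big(1,E_{\nu}\circ\cdots\circ E_{d}(\xi)\big)
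\]
locally uniformly in $\xi$, for $1\leq\nu\leq d$.
It follows that $\Theta(0,\cdot)\to(0,\Pi)$.
It also follows that $F_{\nu}\circ\Theta(0,\cdot)$ converges to the exponential of an entire function, which has no zeros.
So there are $q_{*}$ and $\Lambda$ with the following property.
Whenever all $q_{\nu}\geq q_{*}$, the map $\Theta$ is defined near $\{0\}\times\cK$, assertion $(\mathrm{iii})$ holds, and
\begin{equation}\label{eq:holes}
\varsigma_{\nu}:=|x|^{2}-\Lambda-\log|F_{\nu}|<0\quad\text{on}\ \Theta(\{0\}\times\cK),\ \text{for all}\ \nu.
\end{equation}
Since $(Y_{d},\Xi_{d})\circ\Theta=(e^{Q_{d}v},\xi)$, the map $\Theta$ is injective for small $|v|$.

Put
\[
G_{\nu}:=\log|F_{\nu}|+\gamma(\varsigma_{\nu})\quad\text{and}\quad\lambda_{\nu}:=\gamma'(\varsigma_{\nu}).
\]
Near the zeros of $F_{\nu}$ we have $G_{\nu}=|x|^{2}-\Lambda-1$ and $\lambda_{\nu}=1$.
Thus both functions are smooth on $\CC^{n}$, and
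\[
\cL G_{\nu}=\gamma'(\varsigma_{\nu})|dx|^{2}+\gamma''(\varsigma_{\nu})|\partial\varsigma_{\nu}|^{2}\geq\lambda_{\nu}|dx|^{2}.
\]
By \eqref{eq:gamma}, there is $M_{\nu}$, independent of $q_{\nu},\dots,q_{d}$, such that on $\overline{\BB}_{4}$
\[
\|G_{\nu}\|_{C^{J+2}}\leq M_{\nu}\quad\text{and}\quad|D^{l}\cL G_{\nu}|\leq M_{\nu}\lambda_{\nu}^{1-\theta}\quad\text{for}\ 0\leq l\leq J.
\]
Choose $q_{1},q_{2},\dots,q_{d}\geq q_{*}$, in this order, so that $M_{\nu}Q_{\nu}^{-\theta}\leq\eta/d$.
Then $G:=\sum_{\nu}G_{\nu}/Q_{\nu}$ and $\lambda:=\sum_{\nu}\lambda_{\nu}/Q_{\nu}$ satisfy $(\mathrm{i})$.
After shrinking the domain of $\Theta$, \eqref{eq:holes} gives $G_{\nu}=\log|F_{\nu}|$ on its image.
Now $(\mathrm{ii})$ follows from \eqref{eq:logY}.
\end{proof}

\section{Complex $k$-Hessian equation}

Both theorems are deduced from the following local statement.

\begin{proposition}\label{prop:local}
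For all $N\geq N_{0}$ and $J\geq2$, there is an admissible function $w\in C^{\infty}(\overline{\BB}_{4})$ such that $|w|\leq C$, $w=|x|^{2}$ for $|x|\geq3$, and
\begin{gather}
\big\|\sigma_{k}[w]^{p_{j}}\big\|_{C^{j}(\overline{\BB}_{4})}\leq C_{j}(\log N)^{C_{j}}N^{j/2}\quad\text{for}\ 1\leq j\leq J,\label{eq:cost}\\
\sup_{\BB_{4}}|D^{2}w|\geq cN.\label{eq:gain}
\end{gather}
The constants do not depend on $N$ or $J$.
\end{proposition}

\begin{proof}
Fix $N$ and $J$, and let $\Psi,W,H,\cF$ be given by Lemma \ref{lem:model}.
The parameters below may depend on $N$ and $J$, and they are chosen in the order in which they are fixed in the text.
The width $\rho\in(0,1)$ of the tube tends to $0$ after all choices in Steps 1 and 2 have been made.

\par\vspace{2mm}
\textbf{Step 1: choice of parameters.}
Put $\varepsilon:=r_{0}^{2}$.
By \eqref{eq:shift}, there is $M_{0}$ such that
\begin{equation}\label{eq:M0}
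\sigma_{k}\big(A+M_{0}\rho^{2}|dx|^{2}\big)\geq\sigma_{k}(A)+\rho^{2k-2}\big(\sup\nolimits_{X}\cF+1\big)
\end{equation}
for all $\rho>0$ and all forms $A\geq0$ of Euclidean trace at least $1/4$.
Set
\[
M_{1}:=2M_{0}+\sup\nolimits_{X}|\Psi|\quad\text{and}\quad T:=M_{1}/\varepsilon.
\]
Choose $\delta>0$ so small that the radii $R_{i}:=1+i\delta$, $i=1,2,3$, satisfy
\begin{equation}\label{eq:radii}
R_{3}^{2}\leq2\quad\text{and}\quad M_{0}\big(R_{3}^{2}-(1-\delta)^{2}\big)\leq\varepsilon.
\end{equation}

Let $X':=X\cap\{|z|\leq1,\ \tau\leq m(T+1)\}$ and $I:=|dy|^{2}+|dz|^{2}$.
On $X'$, the form $H$ stays in a compact set of positive forms.
Choose $\eta_{1}\in(0,\varepsilon]$ such that the same is true of $H-\eta_{1}|dz|^{2}$.
We have $(H\pm\eta_{1}|dz|^{2})^{\flat}=H^{\flat}\pm\eta_{1}|dz|^{2}$.
So by compactness there are $\eta_{2},\eta_{3}>0$ such that the forms
\[
H^{\pm}:=H\pm\eta_{1}|dz|^{2}\mp2\eta_{2}I
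\]
are uniformly positive on $X'$ and satisfy
\begin{equation}\label{eq:gap}
\cS_{z}(H^{-})+2\eta_{3}\leq\cF\leq\cS_{z}(H^{+})-2\eta_{3}\quad\text{on}\ X'.
\end{equation}
The full Levi form $\cL W$ is bounded on $X$.
Hence there is $M_{2}\geq M_{1}$ such that
\begin{equation}\label{eq:M2}
\Big|\cL W\big|_{dh=2\alpha+\cE}-H\Big|\leq\eta_{2}I+M_{2}|\cE|^{2}\quad\text{for every covector}\ \cE.
\end{equation}

Let $\chi_{1}$ be a cutoff function on $\CC$ with compact support, equal to $1$ near the closed unit disc.
Since $\cF$ is bounded and independent of $y$ for $|y|\geq1$, we can choose $L>1$ so large that $M_{1}L^{-2}\leq\min\{\varepsilon,\eta_{2}\}$ and
\begin{equation}\label{eq:L}
\big|D_{y}^{j}\big(\chi_{1}(y/L)\cF\big)^{p_{j}}\big|\leq1\quad\text{for}\ |y|\geq L,\ 1\leq j\leq J.
\end{equation}

Apply Lemma \ref{lem:domain} with this $T$ and with some $\eta<\min\{K^{-2},\varepsilon/M_{2}\}$.
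Let
\[
\Omega_{*}:=\{\xi\in\Omega:\ |\Pi(\xi)|<1\}\quad\text{and}\quad\cU:=\{|y|<L\}\times\Omega_{*}.
\]
Let $\cK$ be a compact neighborhood of $\overline{\Omega}_{*}$ near which $h$ is holomorphic, and on which $|\Pi|<1+\delta/2$ and $\tau>-K^{-2}$.
By substituting $z=\Pi(\xi)$ and $h=h(\xi)$, we regard $\Psi,W,\cF$ as functions, and $H,H^{\pm},I$ as forms, on $\CC\times\cK$.
This substitution maps $\cU$ into $X'$.

\par\vspace{2mm}
\textbf{Step 2: the background.}
Apply Lemma \ref{lem:leaf} to $\Pi,\cK,J$, with a small number $\eta_{4}<\delta/2$ in place of $\eta$, and put $\psi:=\re x_{0}+G$.
We take $\eta_{4}$ so small that $2\partial\psi-dx_{0}$ has Euclidean norm at most $1/2$ on $\overline{\BB}_{4}$.
On the image of $\Theta$ we have $2\partial\psi=dv$.
We use there the coordinates $(y,\xi)$ defined by
\[
x=\Theta(\rho y,\xi).
\]
For small $\rho$, they identify $\operatorname{supp}\chi_{1}(\cdot/L)\times\cK$ with a subset of $\BB_{R_{1}}$ on which $\big||x|-|\Pi(\xi)|\big|<\delta/2$.

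By \eqref{eq:schur},
\[
\rho^{2}H^{\pm}=H^{\pm}_{y\bar{y}}\,|dv+\rho\varpi^{\pm}|^{2}+\rho^{2}(H^{\pm})^{\flat},
\]
where $\varpi^{\pm}$ and $(H^{\pm})^{\flat}$ are bounded forms in $d\xi$.
So \eqref{eq:rank} gives, uniformly on $\cU$,
\[
\lim_{\rho\to0}\rho^{2-2k}\sigma_{k}(\rho^{2}H^{\pm})=H^{\pm}_{y\bar{y}}\,\|dv\|_{g}^{2}\,\sigma_{k-1}\big((H^{\pm})^{\flat};\Theta(0,\cdot)^{*}g\big).
\]
As $\eta_{4}\to0$, we have $dv\to dx_{0}$, and $\Theta(0,\cdot)\to(0,\Pi)$ in $C^{1}$.
Since $d\Pi$ is invertible on $\cK$, the right side then tends uniformly to $\cS_{z}(H^{\pm})$.
We fix $\eta_{4}$ so that the difference is at most $\eta_{3}$.
By \eqref{eq:gap}, for all small $\rho$,
\begin{equation}\label{eq:strict}
\sigma_{k}(\rho^{2}H^{-})<\rho^{2k-2}\cF\quad\text{and}\quad\rho^{2k-2}\cF+\rho^{2k}<\sigma_{k}(\rho^{2}H^{+})\quad\text{in}\ \cU.
\end{equation}

Let $\chi_{0}$ be a fixed cutoff function, equal to $1$ on $\BB_{2}$ and supported in $\BB_{3}$.
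Define
\[
w_{0}:=2\chi_{0}(\psi+4)^{2}+A_{0}\big(\gamma(|x|^{2}-R_{1}^{2})+R_{1}^{2}+1\big).
\]
For $|x|\geq2$ the second term equals $A_{0}|x|^{2}$.
We fix $A_{0}\geq1$, depending only on $n$, so that $\cL w_{0}\geq|dx|^{2}$ there.
Note that $\|w_{0}\|_{C^{2}}\leq C$.
In $\BB_{2}$,
\[
\cL w_{0}=|2\partial\psi|^{2}+A',\qquad A':=4(\psi+4)\cL G+A_{0}\cL\big(\gamma(|x|^{2}-R_{1}^{2})\big).
\]
Put $\lambda':=\lambda+\gamma'(|x|^{2}-R_{1}^{2})$, with $\lambda$ from Lemma \ref{lem:leaf}.
That lemma and \eqref{eq:gamma} give $\lambda'\leq C$, $A'\geq\lambda'|dx|^{2}$, and $|D^{l}A'|\leq C_{l}(\lambda')^{1-\theta}$ for $l\leq J$.

Let $f_{0}:=\sigma_{k}[w_{0}]$.
By \eqref{eq:rank}, in $\BB_{2}$ we have $f_{0}\geq c(\lambda')^{k-1}$.
Moreover, $f_{0}$ is a sum of monomials of degree $k-1$ or $k$ in the entries of $A'$, whose coefficients have $C^{l}$ norm at most $C_{l}$ for $l\leq J$.
Thus $|D^{l}f_{0}|\leq C_{l}f_{0}^{1-\theta}$ in $\BB_{2}$ for $l\leq J$.
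The same bound holds for $2\leq|x|\leq4$, where $f_{0}\geq c$.
Lemma \ref{lem:root} yields
\begin{equation}\label{eq:f0}
\|f_{0}^{p_{j}}\|_{C^{j}(\overline{\BB}_{4})}\leq C_{j}\quad\text{for}\ 1\leq j\leq J.
\end{equation}
The function $w_{0}$ is plurisubharmonic, and strictly so for $|x|>R_{1}$.
On the part of the image of $\Theta$ that lies in $\BB_{R_{1}}$, we have
\begin{equation}\label{eq:rankone}
\cL w_{0}=|dv|^{2}=\rho^{2}|dy|^{2}\quad\text{and}\quad f_{0}=0.
\end{equation}

\par\vspace{2mm}
\textbf{Step 3: the right-hand side.}
Let $\chi_{2}$ be a cutoff function equal to $1$ on $\Omega_{*}$ and supported in the interior of $\cK$.
Define
\[
f_{1}:=\rho^{2k-2}\chi_{1}(y/L)\,\chi_{2}(\xi)\,\cF,
\]
extended by zero.
Then $f_{1}^{p_{j}}=\rho^{j}\Phi_{j}(v/\rho,\xi)$, where $\Phi_{j}:=(\chi_{1}(y/L)\chi_{2}\cF)^{p_{j}}$ is a compactly supported $C^{j}$ function that does not depend on $\rho$.
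The coordinates $(v,\xi)$ do not depend on $\rho$ either.
Hence, in a derivative of $f_{1}^{p_{j}}$ of order at most $j$, all terms are $O(\rho)$ except the one in which $\Phi_{j}$ is differentiated $j$ times in $y$.
Since $dv$ has norm at most $2$, \eqref{eq:Fbound} and \eqref{eq:L} give, for small $\rho$,
\begin{equation}\label{eq:f1}
\|f_{1}^{p_{j}}\|_{C^{j}(\overline{\BB}_{4})}\leq C_{j}(\log N)^{C_{j}}N^{j/2}\quad\text{for}\ 1\leq j\leq J.
\end{equation}
By \eqref{eq:rankone}, the supports of $f_{0}$ and $f_{1}$ are disjoint.

Let $\chi_{3}$ be a cutoff function equal to $1$ near $\overline{\BB}_{R_{1}}$ and supported in $\BB_{R_{2}}$.
Set
\[
f:=f_{0}+f_{1}+\epsilon_{\rho}\chi_{3},\qquad0<\epsilon_{\rho}\leq\rho^{2k}.
\]
This function is smooth and positive on $\overline{\BB}_{4}$.
For fixed $\rho$ and $j\leq J$, we have $f^{p_{j}}\to f_{0}^{p_{j}}+f_{1}^{p_{j}}$ in $C^{j}$ as $\epsilon_{\rho}\to0$.
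Near $\overline{\BB}_{R_{1}}$ this follows from Lemma \ref{lem:root}, and elsewhere from the positivity of $f_{0}$.
By \eqref{eq:f0} and \eqref{eq:f1}, we can therefore choose $\epsilon_{\rho}$ so that
\begin{equation}\label{eq:f}
\|f^{p_{j}}\|_{C^{j}(\overline{\BB}_{4})}\leq C_{j}(\log N)^{C_{j}}N^{j/2}\quad\text{for}\ 1\leq j\leq J.
\end{equation}

By \eqref{eq:M0}, the strictly plurisubharmonic function $w_{0}+M_{0}\rho^{2}(|x|^{2}-R_{3}^{2})$ is a subsolution of
\[
\sigma_{k}[u]=f\quad\text{in}\ \BB_{R_{3}},\qquad u=w_{0}\quad\text{on}\ \partial\BB_{R_{3}}.
\]
Let $u$ be the smooth admissible solution given by Lemma \ref{lem:CP}, and put $U:=(u-w_{0})/\rho^{2}$.
Since $f\geq f_{0}$, the comparison principle gives
\begin{equation}\label{eq:crude}
-M_{0}\big(R_{3}^{2}-|x|^{2}\big)\leq U\leq0\quad\text{in}\ \BB_{R_{3}}.
\end{equation}

\par\vspace{2mm}
\textbf{Step 4: comparison with the model.}
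On $\cU$ define
\[
\cP:=\varepsilon+\eta_{1}\big(1-|\Pi|^{2}\big)+M_{1}L^{-2}|y|^{2}+\varepsilon(2-\re h)-M_{2}\beta.
\]
All five terms are nonnegative, because $2-\re h\geq1+\tau\geq0$.
We claim that, for small $\rho$,
\begin{equation}\label{eq:claim}
|U-\Psi|\leq\cP\quad\text{in}\ \cU.
\end{equation}

First consider a boundary point of $\cU$.
If $|\Pi|=1$ there, then $\Psi=0$, and $|U|\leq\varepsilon$ by \eqref{eq:radii} and \eqref{eq:crude}.
Otherwise $|y|=L$ or $\xi\in\partial\Omega$.
In these cases $\liminf\cP\geq M_{1}$, by Lemma \ref{lem:domain}$(\mathrm{iii})$ and the choice of $T$ and $M_{2}$, while $|U-\Psi|\leq M_{1}$ by \eqref{eq:crude}.
Thus $\limsup(|U-\Psi|-\cP)\leq0$ at every boundary point.

Next, Lemma \ref{lem:domain}$(\mathrm{ii})$ gives
\[
\cL\cP\leq-\eta_{1}|dz|^{2}+\eta_{2}|dy|^{2}-M_{2}|\cE|^{2}.
\]
The map $(y,\xi)\mapsto(y,\Pi(\xi),h(\xi))$ is holomorphic, and $dh=2\alpha+\cE$ along it.
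By \eqref{eq:M2}, the Levi forms on $\cU$ therefore satisfy
\[
\cL(W+\cP)\leq H^{-}\quad\text{and}\quad\cL(W-\cP)\geq H^{+}.
\]
By \eqref{eq:rankone}, in $\cU$ we also have
\[
\cL u=\rho^{2}\cL\big(|y|^{2}+U\big)\quad\text{and}\quad f=\rho^{2k-2}\cF+\epsilon_{\rho}.
\]
At an interior maximum of $U-\Psi-\cP$, we would get $\cL u\leq\rho^{2}H^{-}$, and hence $f\leq\sigma_{k}(\rho^{2}H^{-})$.
At an interior minimum of $U-\Psi+\cP$, we would get $\cL u\geq\rho^{2}H^{+}$, and hence $f\geq\sigma_{k}(\rho^{2}H^{+})$.
Both contradict \eqref{eq:strict}.
This proves \eqref{eq:claim}.

For $\xi=o$ and $|y|\leq1$ we have $\cP\leq6\varepsilon=6r_{0}^{2}$.
Let $\hat{x}:=\Theta(0,o)$, and choose $\mathbf{e}\in\CC^{n}$ with $|\mathbf{e}|\leq2r_{0}$ and $dv(\mathbf{e})=y_{0}$ at $\hat{x}$.
As $\rho\to0$, the coordinates $(y,\xi)$ of the points $\hat{x}\pm\rho\mathbf{e}$ tend to $(\pm y_{0},o)$.
The functions $\Psi$ and $\cP$ of $(y,\xi)$ are continuous and do not depend on $\rho$.
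By \eqref{eq:claim} and Lemma \ref{lem:model}$(\mathrm{iii})$, for small $\rho$,
\[
U(\hat{x}+\rho\mathbf{e})+U(\hat{x}-\rho\mathbf{e})-2U(\hat{x})\geq(cN-25)r_{0}^{2}.
\]
The left side is at most $4r_{0}^{2}\sup_{\BB_{1}}|D^{2}(u-w_{0})|$.
Since $|D^{2}w_{0}|\leq C$, we conclude that, for $N\geq N_{0}$,
\begin{equation}\label{eq:big}
\sup_{\BB_{1}}|D^{2}u|\geq cN.
\end{equation}

\par\vspace{2mm}
\textbf{Step 5: gluing.}
In the shell $R_{2}<|x|<R_{3}$, the function $w_{0}$ is strictly plurisubharmonic and $\sigma_{k}[u]=\sigma_{k}[w_{0}]=f_{0}$.
For a real symmetric matrix $Q$, let $Q^{1,1}$ be the Levi form of a quadratic function with real Hessian $Q$.
For $x$ in the shell, let $F(Q,x)$ be the unique real number $t$ such that the form $\cL w_{0}(x)+Q^{1,1}-tg$ has eigenvalues in $\Gamma_{k}$ and has $\sigma_{k}$ equal to $f_{0}(x)$.

By the implicit function theorem and ellipticity, $F$ satisfies the hypotheses of Lemma \ref{lem:Savin} on each closed ball in the shell.
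It does not depend on $\rho$, and $F(D^{2}(u-w_{0}),x)=0$.
By \eqref{eq:crude}, $u-w_{0}\to0$ uniformly as $\rho\to0$.
Hence $u-w_{0}\to0$ in $C^{\infty}$ on compact subsets of the shell.

Let $\chi_{4}$ be a cutoff function equal to $1$ near $\overline{\BB}_{R_{2}}$ and supported in $\BB_{R_{3}}$.
Set
\[
w:=A_{0}^{-1}\big(w_{0}+\chi_{4}(u-w_{0})\big).
\]
On the support of $d\chi_{4}$ we have $A_{0}w\to w_{0}$ in $C^{\infty}$.
There $w$ is admissible for small $\rho$, and $\sigma_{k}[A_{0}w]^{p_{j}}\to f_{0}^{p_{j}}$ in $C^{j}$.
Elsewhere $A_{0}w$ coincides locally with $u$ or with $w_{0}$ (we take $\chi_4$ radial and strictly decreasing where $0<\chi_4<1$).
So $w$ is admissible there as well, and $\sigma_{k}[A_{0}w]=f$.
For small $\rho$, the estimates \eqref{eq:cost} and \eqref{eq:gain} now follow from \eqref{eq:f0}, \eqref{eq:f} and \eqref{eq:big}.
Clearly $|w|\leq C$, and $w=|x|^{2}$ for $|x|\geq3$.
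\end{proof}

We now place rescaled copies of these functions in a sequence of balls that converge to $x_{*}$.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:dir}]
Take holomorphic coordinates centered at $x_{*}$, and let $g$ be the metric of $\omega$.
For Theorem \ref{thm:main}, let $\varphi$ be a local potential of $\omega$.
For Theorem \ref{thm:dir}, let $\varphi$ be a smooth strictly plurisubharmonic function on $\overline{D}$ that vanishes on $\partial D$.
We will change $\varphi$ only in a compact subset of a small ball $\BB_{d}$.

Adding a pluriharmonic polynomial, which is subtracted again at the end, we may assume that $\varphi(0)=0$ and $\varphi\geq2c_{0}|x|^{2}$ on $\overline{\BB}_{d}$ for some $c_{0}>0$.
Replace $\varphi$ in $\BB_{d}$ by a regularized maximum of $\varphi$ and $c_{0}(|x|^{2}+d^{2}/2)$.
The result is smooth and strictly plurisubharmonic.
It equals $\varphi$ near $\partial\BB_{d}$, and it equals $c_{0}|x|^{2}$ plus a constant near $0$.

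Let $\mu_{i}:=e^{-i^{2}}$, and fix a large integer $i_{0}$.
Choose a smooth nondecreasing function $a>0$ on $(0,\infty)$ with
\[
a(|x|^{2})=
\begin{cases}
c_{0}&\text{for}\ |x|\geq4^{1-i_{0}},\\
\mu_{i}&\text{for}\ 4^{-i}\leq|x|\leq3\cdot4^{-i},\ i\geq i_{0}.
\end{cases}
\]
In the gaps, we interpolate $\log a$ by rescalings of one monotone cutoff function.
Near $0$, replace $c_{0}|x|^{2}$ by $\int_{0}^{|x|^{2}}a(t)\,dt$ plus the matching constant, and call the new function $\varphi_{0}$.
For small $x\neq0$,
\[
\cL\varphi_{0}=a\Big(|dx|^{2}+(\log a)'\,\big|\partial|x|^{2}\big|^{2}\Big)>0.
\]
Consider the shell $4^{-i}\leq|x|\leq4^{1-i}$, where $i>i_{0}$.
On it we have $a\leq\mu_{i-1}$ and $a^{-k}\sigma_{k}[\varphi_{0}]\geq c$.
The $C^{j}$ norms of $\log a(|x|^{2})$ and $a^{-k}\sigma_{k}[\varphi_{0}]$ are at most $C_{j}^{\,i}$.
Hence, on this shell,
\begin{equation}\label{eq:shell}
\big\|\sigma_{k}[\varphi_{0}]^{p_{j}}\big\|_{C^{j}}\leq C_{j}^{\,i}\mu_{i-1}^{kp_{j}}\to0\quad\text{as}\ i\to\infty.
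\end{equation}

For $i\geq i_{0}$, choose $\hat{x}_{i}$ with $|\hat{x}_{i}|=2\cdot4^{-i}$.
Put $\delta_{i}:=4^{-i-1}$, and let $B_{i}$ be the ball with center $\hat{x}_{i}$ and radius $4\delta_{i}$.
These balls are disjoint, and
\[
\varphi_{0}(\hat{x}_{i}+\delta_{i}x)=\mu_{i}\delta_{i}^{2}|x|^{2}+\text{an affine function},\qquad x\in\BB_{4}.
\]
The metrics on $\overline{\BB}_{4}$ with coefficients $g_{a\bar{b}}(\hat{x}_{i}+\delta_{i}x)$ satisfy bounds independent of $i$.
Apply Proposition \ref{prop:local} to the $i$-th of these metrics, with
\[
J=i\quad\text{and}\quad N=N_{i}:=\mu_{i}^{-\frac{2k-1}{2k-2}},
\]
and let $w_{i}$ be the resulting function.
In each $B_{i}$, replace $\mu_{i}\delta_{i}^{2}|x|^{2}$ by $\mu_{i}\delta_{i}^{2}w_{i}(x)$.
We obtain a continuous function $\tilde{\varphi}$ that is smooth and admissible away from $0$.

Let $f:=\sigma_{k}[\tilde{\varphi}]$ away from $0$, and $f(0):=0$.
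In $B_{i}$ we have $f(\hat{x}_{i}+\delta_{i}x)=\mu_{i}^{k}\sigma_{k}[w_{i}](x)$.
Since $\mu_{i}^{kp_{j}}N_{i}^{j/2}=\mu_{i}^{j/(4k-4)}$, estimate \eqref{eq:cost} gives, for fixed $j$ and $i\geq j$,
\[
\|f^{p_{j}}\|_{C^{j}(B_{i})}\leq C_{j}\,\delta_{i}^{-j}(\log N_{i})^{C_{j}}\mu_{i}^{\frac{j}{4k-4}}\to0\quad\text{as}\ i\to\infty.
\]
Together with \eqref{eq:shell}, this shows that $f^{p_{j}}$ and its derivatives of order at most $j$ tend to zero at the origin.
Hence $f^{p_{j}}\in C^{j}$, which is \eqref{eq:all}.
On the other hand, \eqref{eq:gain} gives
\begin{equation}\label{eq:blowup}
\sup_{B_{i}}|D^{2}\tilde{\varphi}|\geq c\mu_{i}N_{i}=c\mu_{i}^{-\frac{1}{2k-2}}\to\infty.
\end{equation}

It remains to verify the equation across the origin.
Let $\tilde{\varphi}_{i}$ be equal to $\tilde{\varphi}$ for $|x|\geq3\cdot4^{-i}$, and to $\mu_{i}|x|^{2}$ plus the matching constant for $|x|\leq3\cdot4^{-i}$.
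These functions are smooth and admissible, and they converge uniformly to $\tilde{\varphi}$.
By the estimates above, $f_{i}:=\sigma_{k}[\tilde{\varphi}_{i}]$ satisfies $f_{i}^{p_{j}}\to f^{p_{j}}$ in $C^{j}$ for every $j$.
Therefore $\sigma_{k}[\tilde{\varphi}]=f$ in the weak sense.

For Theorem \ref{thm:dir}, the function $u:=\tilde{\varphi}$ solves the Dirichlet problem, and it is the only solution by the comparison principle \cite{Blocki2005}.
For Theorem \ref{thm:main}, put $u:=\tilde{\varphi}-\varphi$ and $u_{i}:=\tilde{\varphi}_{i}-\varphi$, where $\varphi$ is the original potential.
Outside $\BB_{d}$, extend $u$ and $u_{i}$ by zero, and extend $f$ and $f_{i}$ by $\binom{n}{k}$.
Each $f_{i}$ satisfies \eqref{eq:comp} by Stokes' theorem, and hence so does $f$.
In both cases, \eqref{eq:blowup} shows that $u$ is not $C^{1,1}$ near $x_{*}$.
Finally, $u_{i}=u$ on $B_{i-1}$, so $\|u_{i}\|_{C^{2}(M)}\to\infty$.
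\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:root}]
The hypothesis with $l=0$ gives $f^{\theta}\leq\Lambda$.
For $0<\epsilon\leq1$ and $0\leq l\leq j$, the chain rule gives
\[
\big|D^{l}(f+\epsilon)^{p_{j}}\big|\leq C(\Lambda,j)\,(f+\epsilon)^{p_{j}-j\theta},
\]
and $p_{j}-j\theta>0$.
Thus these derivatives are bounded, and they are uniformly small where $f+\epsilon$ is small.
As $\epsilon\to0$, they converge uniformly on each set $\{f\geq t\}$ with $t>0$.
Hence $(f+\epsilon)^{p_{j}}$ is a Cauchy family in $C^{j}$, and its limit is $f^{p_{j}}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:Koebe}]
Consider all holomorphic coverings $\xi:\Sigma\to\CC\setminus A'$, with $A'$ closed and discrete, such that $p=\Pi\circ\xi$ for some exponential tower $\Pi$.
The map $p$ itself is one of them, with the empty composition as $\Pi$.
The deck group $\mathcal{G}(\xi)$ acts transitively on the fibers of $\xi$ and is contained in $\mathcal{G}(p)$.
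Since $\mathcal{G}(p)$ acts properly discontinuously, the set
\[
\mathcal{N}(\xi):=\{\sigma\in\mathcal{G}(\xi):\ \sigma U\cap U\neq\emptyset\}
\]
is finite.
Choose $\xi$ for which it has the fewest elements.
We show that this $\xi$ is injective on $U$.

Let $a\in A'$ and $e_{a}(t):=a+e^{t}$.
The map $e_{a}:\CC\setminus e_{a}^{-1}(A')\to\CC\setminus A'$ is a covering, so a lift $\xi':=\log(\xi-a)$ belongs to the class above.
We have $\mathcal{N}(\xi')\subset\mathcal{N}(\xi)$, and by minimality equality holds.
Consequently, two points of $U$ with the same value of $\xi$ also have the same value of $\xi'$.
This means that $\log(t-a)$ has a single-valued branch on $\xi(U)$.

Since $a\in A'$ was arbitrary, no simple closed polygon in $\xi(U)$ surrounds a point of $A'$.
Every loop in $\xi(U)$ is homotopic to a product of conjugates of such polygons, and is therefore contractible in $\CC\setminus A'$.
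Now let two points of $U$ have the same image under $\xi$, and join them by a path in $U$.
The image of this path is a contractible loop, so the path itself is closed.
Hence $\xi$ is injective on $U$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Blocki2003}
Z. B{\l}ocki, \emph{Regularity of the degenerate Monge-Amp\`ere equation on compact K\"ahler manifolds}, Math. Z. \textbf{244} (2003), 153--161.

\bibitem{Blocki2005}
Z. B{\l}ocki, \emph{Weak solutions to the complex Hessian equation}, Ann. Inst. Fourier \textbf{55} (2005), 1735--1756.

\bibitem{Blocki2012}
Z. B{\l}ocki, \emph{On geodesics in the space of K\"ahler metrics}, in: Advances in Geometric Analysis, Adv. Lect. Math. \textbf{21}, International Press, 2012, 3--19.

\bibitem{BS1992}
S. Bu and W. Schachermayer, \emph{Approximation of Jensen measures by image measures under holomorphic functions and applications}, Trans. Amer. Math. Soc. \textbf{331} (1992), 585--608.

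\bibitem{Chu2021}
J. Chu, \emph{$C^{1,1}$ regularity of degenerate complex Monge-Amp\`ere equations and some applications}, Anal. PDE \textbf{14} (2021); arXiv:1807.06201.

\bibitem{ChuMcCleerey2021}
J. Chu and N. McCleerey, \emph{Fully non-linear degenerate elliptic equations in complex geometry}, J. Funct. Anal. \textbf{281} (2021); arXiv:2010.03431.

\bibitem{CTW2017}
J. Chu, V. Tosatti and B. Weinkove, \emph{On the $C^{1,1}$ regularity of geodesics in the space of K\"ahler metrics}, Ann. PDE \textbf{3} (2017), Paper No. 15.

\bibitem{CP2022}
T. C. Collins and S. Picard, \emph{The Dirichlet problem for the $k$-Hessian equation on a complex manifold}, Amer. J. Math. \textbf{144} (2022); arXiv:1909.00447.

\bibitem{DK2017}
S. Dinew and S. Ko{\l}odziej, \emph{Liouville and Calabi-Yau type theorems for complex Hessian equations}, Amer. J. Math. \textbf{139} (2017), 403--415.

\bibitem{DinewLu2015}
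S. Dinew and C. H. Lu, \emph{Mixed Hessian inequalities and uniqueness in the class $\mathcal{E}(X,\omega,m)$}, Math. Z. \textbf{279} (2015), 753--766.

\bibitem{DPZ2019}
S. Dinew, S. Pli\'s and X. Zhang, \emph{Regularity of degenerate Hessian equations}, Calc. Var. Partial Differential Equations \textbf{58} (2019); arXiv:1805.05761.

\bibitem{Guan1997}
P. Guan, \emph{$C^{2}$ a priori estimates for degenerate Monge-Amp\`ere equations}, Duke Math. J. \textbf{86} (1997), 323--346.

\bibitem{GTW1999}
P. Guan, N. S. Trudinger and X.-J. Wang, \emph{On the Dirichlet problem for degenerate Monge-Amp\`ere equations}, Acta Math. \textbf{182} (1999), 87--104.

\bibitem{GuanZhang2021}
P. Guan and X. Zhang, \emph{A class of curvature type equations}, Pure Appl. Math. Q. \textbf{17} (2021), 865--907.

\bibitem{HMW2010}
Z. Hou, X.-N. Ma and D. Wu, \emph{A second order estimate for complex Hessian equations on a compact K\"ahler manifold}, Math. Res. Lett. \textbf{17} (2010), 547--561.

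\bibitem{Lu2013}
C. H. Lu, \emph{Solutions to degenerate complex Hessian equations}, J. Math. Pures Appl. \textbf{100} (2013), 785--805.

\bibitem{Lyu2026}
Y. Lyu, \emph{Second-order estimates for degenerate complex $k$-Hessian and Christoffel-Minkowski equations}, arXiv:2603.00561.

\bibitem{Lyu2026b}
Y. Lyu, \emph{On the Dirichlet problem for the degenerate $2$-Hessian equation}, arXiv:2610.06853.

\bibitem{Plis2005}
S. Pli\'s, \emph{A counterexample to the regularity of the degenerate complex Monge-Amp\`ere equation}, Ann. Polon. Math. \textbf{86} (2005), 171--175.

\bibitem{Savin2007}
O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations \textbf{32} (2007), 557--578.

\bibitem{Wang1995}
X.-J. Wang, \emph{Some counterexamples to the regularity of Monge-Amp\`ere equations}, Proc. Amer. Math. Soc. \textbf{123} (1995), 841--845.

\bibitem{Yau1978}
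S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation, I}, Comm. Pure Appl. Math. \textbf{31} (1978), 339--411.

\end{thebibliography}

\end{document}
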